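\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry,hyperref,thmtools,thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bbC{\mathbb{C}}
\newcommand\bbQ{\mathbb{Q}}
\newcommand\bbR{\mathbb{R}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\calF{\mathcal{F}}
\newcommand\calL{\mathcal{L}}
\newcommand\calP{\mathcal{P}}
\newcommand\calT{\mathcal{T}}
\DeclareMathOperator{\car}{car}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Av}{Av}

\title[Rigidity of multitriangulations]{Secants of caracol flow polytopes and the rigidity of multitriangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

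\begin{document}
\parskip=5pt

\begin{abstract}
We prove the conjecture of Pilaud and Santos that every $k$-triangulation of a convex polygon is generically minimally rigid in dimension $2k$.
The proof compares two framings of one flow polytope. The planar-framed and length-framed triangulations of the $\nu$-caracol flow polytope each lead to a set of monomials spanning the coordinate ring of the $k$-th secant variety of its toric variety. The first set is a basis for elementary reasons, and the second inherits this property. A degeneration of squared distances then carries it to Euclidean frameworks.
On skew shapes, the same comparison proves a conjecture of Jel\'inek and Karpilovskij, and shows that no layered permutation pattern has fewer avoiders than the monotone pattern of its length.

\vspace{.5cm}
\noindent{\bf \keywordsname}: multitriangulation, generic rigidity, flow polytope, secant variety, skew shape, layered pattern
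\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Multitriangulations are higher analogues of the triangulations of a convex polygon. They originate in extremal graph theory, and they have since turned up in the study of Pfaffian ideals, Schubert polynomials and subword complexes.
Throughout, $k$ is a positive integer, and graphs are simple with vertex set $[n]=\{1,\ldots,n\}$.
An {\em $r$-crossing} is a set of edges $i_1j_1,\ldots,i_rj_r$ with
$$i_1<\cdots<i_r<j_1<\cdots<j_r.$$
These edges cross pairwise when the vertices are placed in order around a convex $n$-gon.
For $n\geq 2k+1$, a {\em $k$-triangulation} of the $n$-gon is an inclusion-maximal graph with no $(k+1)$-crossing.

A graph $G$ with points $p_1,\ldots,p_n\in\bbR^d$ forms a bar-and-joint framework. Its {\em rigidity matrix} is, up to a factor of $2$, the Jacobian matrix of the squared lengths $q_{ij}=\|p_i-p_j\|^2$ of the edges $ij$ of $G$.
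Suppose that the coordinates of the points are algebraically independent over $\bbQ$.
We call $G$ {\em generically stress-free in $\bbR^d$} if the rows of this matrix are linearly independent.
For $n\geq d+1$, the framework is rigid exactly when the matrix has rank $dn-\binom{d+1}{2}$, by Asimow and Roth~\cite{AR78}.
Hence $G$ is {\em generically minimally rigid in $\bbR^d$} exactly when it is generically stress-free and has that many edges.

Capoyleas and Pach~\cite{CP92} showed that a $k$-triangulation has at most $2kn-\binom{2k+1}{2}$ edges. Nakamigawa~\cite{Nak00} and Dress, Koolen and Moulton~\cite{DKM02} showed that equality always holds.
This is the edge count of a minimally rigid graph in $\bbR^{2k}$, and Pilaud and Santos~\cite[Section 8]{PS09} conjectured that every $k$-triangulation is one. The case $k=1$ is classical, and they proved the case $k=2$.
Crespo Ruiz and Santos extended the case $k=2$ to generic points on the moment curve~\cite{CS25}. They also proved, for all $k$, the analogue of the conjecture in which rigidity is replaced by Kalai's hyperconnectivity~\cite{CS24}.
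To our knowledge, the conjecture itself has remained open for every $k\geq 3$.

Our approach starts from an idea of von Bell, Gonz\'alez D'Le\'on, Mayorga Cetina and Yip~\cite{BGMY}.
They triangulate one flow polytope $\calF_{\car(\nu)}$ in two ways. The length framing gives the $\nu$-Tamari complex, which for the staircase $\nu$ is the complex of noncrossing graphs. The planar framing gives a complex of lattice paths. An invariant of the first complex can therefore be computed on the second, where the work is easier.

We carry this comparison from the toric variety of $\calF_{\car(\nu)}$ to its secant varieties.
To a skew shape $L\subset\bbZ^2$ we attach an algebra $A_k(L)$ with two families of monomials, which we call {\em planar-framed} and {\em length-framed} (see Section~\ref{sec.secant}). The flow polytope corresponds to the shape $\calL_\nu$ of lattice points weakly above the path $\nu$.
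We prove four theorems. The first is the tool, and the second settles the conjecture.

\begin{restatable}{theorem}{basisthm}\label{thm.basis}
For every skew shape $L$, the planar-framed monomials form a basis of $A_k(L)$, and the length-framed monomials span $A_k(L)$. If $L=\calL_\nu$, then the length-framed monomials also form a basis.
\end{restatable}

\begin{restatable}{theorem}{rigidthm}\label{thm.rigid}
Every graph with no $(k+1)$-crossing is generically stress-free in $\bbR^{2k}$. In particular, every $k$-triangulation is generically minimally rigid in $\bbR^{2k}$.
\end{restatable}

\begin{restatable}{theorem}{skewthm}\label{thm.skew}
Let $r\geq 2$. Among the fillings of a skew shape with prescribed row and column sums, those with no decreasing $r$-chain are at most as numerous as those with no increasing $r$-chain.
\end{restatable}

\begin{restatable}{theorem}{layeredthm}\label{thm.layered}
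Let $\sigma$ be a layered permutation of length $m$. Then
$$|\Av_n(12\cdots m)|\leq|\Av_n(\sigma)|$$
for every $n$. If a layer of $\sigma$ other than the first and the last has more than one entry, then the inequality is strict for every $n\geq 2m-1$.
\end{restatable}

Table~\ref{tab.framings} shows how the two framings enter.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}
\hline
 & \textbf{Planar framing} & \textbf{Length framing}\\ \hline
Simplices of $\calF_{\car(\nu)}$ & $\nu$-Dyck paths & $\nu$-trees\\ \hline
Monomials avoid & decreasing $(k+1)$-chains & increasing $(k+1)$-chains\\ \hline
Graphs avoid & $(k+1)$-nestings & $(k+1)$-crossings\\ \hline
In $A_k(\calL_\nu)$ & basis & basis\\ \hline
In $A_k(L)$ & basis & spanning set\\ \hline
\end{tabular}
\medskip
\caption{The two families of monomials.}
\label{tab.framings}
\end{table}

Theorem~\ref{thm.basis} is known in the language of ladder determinantal ideals. The planar-framed basis goes back to Narasimhan~\cite{Nar86}, Sturmfels~\cite{Stu90} and Herzog and Trung~\cite{HT92}, and our proof of it specializes an argument of Sturmfels and Sullivant~\cite{SS06}. The length-framed basis also follows from the work of Knutson and Miller~\cite{KM05}, whose pipe dreams were linked to multitriangulations by Stump~\cite{Stump11} and by Serrano and Stump~\cite{SS12}. Jonsson and Welker~\cite{JW07} used a similar comparison of Hilbert functions for Pfaffian ideals.

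The closest predecessor of Theorem~\ref{thm.rigid} is due to Crespo Ruiz~\cite{Cre23}. He splits each vertex of a $k$-triangulation in two and obtains an independent set in the algebraic matroid of matrices of rank $k$.
Our new step is Lemma~\ref{lem.degeneration}, which passes from matrices of rank $k$ to distances in dimension $2k$.
For $k=1$, related degenerations appear in the work of Bernstein~\cite{Ber17} and of Capco et al.~\cite{CGGKLS}.

Theorem~\ref{thm.skew} was conjectured for transversals by Jel\'inek and Karpilovskij~\cite{JK21}. That paper treats $r=2$, extending~\cite{Jel08}, and proves equality for a special class of shapes.
The inequality in Theorem~\ref{thm.layered} is part of a conjecture of Burstein~\cite{Bur98}. B\'ona~\cite{Bon07} proved the weaker inequality between the exponential growth rates.

Section~\ref{sec.secant} introduces $A_k(L)$ and shows that both families of monomials span it.
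Sections~\ref{sec.planar} and~\ref{sec.length} treat the two framings in turn and prove Theorem~\ref{thm.basis}.
Section~\ref{sec.rigidity} proves Theorem~\ref{thm.rigid}.
Section~\ref{sec.skew} gives the second application, Theorems~\ref{thm.skew} and~\ref{thm.layered}.

\section{The family of secant algebras}\label{sec.secant}

\subsection{Shapes, fillings and chains}

We use Cartesian coordinates, so the point $(x,y)$ lies in column $x$ and row $y$.

\begin{definition}
A {\em skew shape} is a finite set $L\subset\bbZ^2$ with the following property. If $(x,y)$ and $(x',y')$ are in $L$, with $x\leq x'$ and $y\geq y'$, then every lattice point of $[x,x']\times[y',y]$ is in $L$.
\end{definition}

These are the usual skew Young diagrams in English notation.
Given a path $\nu$ of north and east steps from $(0,0)$ to $(b,a)$, we write $\calL_\nu$ for the set of lattice points of $[0,b]\times[0,a]$ weakly above $\nu$. It is a Ferrers shape justified to the northwest, and so it is a skew shape.

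\begin{definition}
Consider points $(x_1,y_1),\ldots,(x_r,y_r)$ of $L$ with $x_1<\cdots<x_r$, such that every lattice point of their bounding rectangle is in $L$.
They form an {\em increasing $r$-chain} if $y_1<\cdots<y_r$, and a {\em decreasing $r$-chain} if $y_1>\cdots>y_r$.
\end{definition}

For a decreasing chain, the condition on the rectangle holds automatically.

A {\em filling} of $L$ is a function $f:L\to\bbZ_{\geq0}$. Its {\em margins} are its row sums and column sums, and its {\em size} is the sum of all its entries. A chain of $f$ is a chain contained in the support of $f$. We put
\begin{align*}
\calP_k(L)&=\{\text{fillings of $L$ with no decreasing $(k+1)$-chain}\},\\
\calT_k(L)&=\{\text{fillings of $L$ with no increasing $(k+1)$-chain}\}.
\end{align*}
The {\em weight} of a filling is $\wt(f)=\sum_{(x,y)\in L}xy\,f(x,y)$.

\subsection{The secant algebra}

Take indeterminates $u_{x,s}$ and $v_{y,s}$ for $x,y\in\bbZ$ and $s\in[k]$, and set
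\begin{equation}\label{eq.z}
z_{xy}=\sum_{s=1}^k u_{x,s}v_{y,s},
\qquad
z^f=\prod_{(x,y)\in L}z_{xy}^{\,f(x,y)}.
\end{equation}

\begin{definition}
The {\em $k$-th secant algebra} $A_k(L)$ is the $\bbC$-algebra generated by the polynomials $z_{xy}$ with $(x,y)\in L$.
We call the products $z^f$ with $f\in\calP_k(L)$ the {\em planar-framed monomials}, and those with $f\in\calT_k(L)$ the {\em length-framed monomials}.
\end{definition}

The polynomial $z^f$ is homogeneous in $u_{x,1},\ldots,u_{x,k}$, of degree equal to the sum of column $x$ of $f$. The same holds for the variables $v_{y,s}$ and the rows. Thus $A_k(L)$ is graded by margins, and more coarsely by size. In either grading, the components have finite dimension.

\begin{remark}\label{rem.flow}
The names come from the case $k=1$ and $L=\calL_\nu$.
By~\cite{BGMY}, the flow polytope $\calF_{\car(\nu)}$ is integrally equivalent to the polytope
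$$\operatorname{conv}\{(\mathbf e_x,\mathbf e_y)\mid (x,y)\in\calL_\nu\}$$
of Ceballos, Padrol and Sarmiento~\cite{CPS19}, so its toric ring is $A_1(\calL_\nu)$.
The faces of its planar-framed triangulation are the sets with no decreasing $2$-chain, and the faces of its length-framed triangulation are the sets with no increasing $2$-chain.
Framed triangulations are unimodular~\cite{DKK12}, so each of the two gives a basis of $A_1(\calL_\nu)$.
For general $k$, formula~\eqref{eq.z} adds $k$ points of the affine toric variety. Hence $A_k(\calL_\nu)$ is the coordinate ring of its $k$-th secant variety.
\end{remark}

\begin{lemma}\label{lem.span}
For every filling $f$ of a skew shape $L$, the product $z^f$ is a linear combination of planar-framed monomials with the margins of $f$. It is also a linear combination of length-framed monomials with those margins.
\end{lemma}

\begin{proof}
Suppose that $f$ has a $(k+1)$-chain $C$ of either kind, occupying columns $x_0<\cdots<x_k$ and rows $y_0<\cdots<y_k$.
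For a permutation $\tau$ of $\{0,\ldots,k\}$, form $f_\tau$ from $f$ by subtracting $1$ at each point of $C$ and adding $1$ at each point $(x_i,y_{\tau(i)})$.
These points lie in the bounding rectangle of $C$, so $f_\tau$ is a filling of $L$. It has the margins of $f$.

By~\eqref{eq.z}, the $(k+1)\times(k+1)$ matrix $(z_{x_iy_j})$ has rank at most $k$. Multiplying its vanishing determinant by the remaining factors of $z^f$ gives
$$\sum_\tau\operatorname{sgn}(\tau)\,z^{f_\tau}=0.$$
Exactly one $\tau$ has $f_\tau=f$, so this expresses $z^f$ through the other terms.

By the rearrangement inequality, $\sum_i x_iy_{\tau(i)}$ has its unique minimum at the decreasing permutation and its unique maximum at the increasing one.
Therefore the other fillings $f_\tau$ all have larger weight than $f$ if $C$ is decreasing, and they all have smaller weight if $C$ is increasing.
Only finitely many fillings have the margins of $f$. Repeatedly rewriting decreasing chains must therefore terminate, and the same is true of repeatedly rewriting increasing chains.
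\end{proof}

\section{The planar-framed basis}\label{sec.planar}

Here we prove that the planar-framed monomials are linearly independent. The reason is that a filling in $\calP_k(L)$ splits into $k$ pieces, each supported on a lattice path. When $L=\calL_\nu$, these supports are faces of the planar-framed triangulation.

\begin{lemma}\label{lem.split}
Every $f\in\calP_k(L)$ is a sum $g_1+\cdots+g_k$ of fillings in $\calP_1(L)$.
\end{lemma}

\begin{proof}
Label each point in the support of $f$ by the greatest length of a decreasing chain of $f$ that ends there. The labels lie in $[k]$.
In a decreasing $2$-chain, the second point has a larger label than the first. We may therefore let $g_s$ agree with $f$ on the points labeled $s$ and vanish elsewhere.
\end{proof}

The next lemma reflects the fact that the planar-framed triangulation is regular and unimodular.

\begin{lemma}\label{lem.sort}
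Let $g\in\calP_1(L)$, and let $h\neq g$ be a filling of $L$ with the same margins. Then $\wt(h)<\wt(g)$.
\end{lemma}

\begin{proof}
List the points of a filling in $\calP_1(L)$ lexicographically, with multiplicity. Both coordinates increase weakly along the list, so the margins determine the list.
Thus $g$ is the only filling in $\calP_1(L)$ with its margins.

It follows that $h$ has a decreasing $2$-chain $(x,y),(x',y')$, with $x<x'$ and $y>y'$.
Subtract $1$ at these two points and add $1$ at $(x,y')$ and at $(x',y)$.
The result is a filling of $L$ with the same margins, and its weight is larger by $(x'-x)(y-y')>0$.
Repeating this step must eventually lead to a filling in $\calP_1(L)$, which can only be $g$.
\end{proof}

\begin{proposition}\label{prop.planar}
For every skew shape $L$, the family $(z^f)_{f\in\calP_k(L)}$ is a basis of $A_k(L)$.
\end{proposition}

\begin{proof}
The family spans by Lemma~\ref{lem.span}.
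Suppose that $\sum_{f\in\calP_k(L)}c_fz^f=0$ is a nontrivial relation. Among the fillings with a nonzero coefficient, choose $g$ of least weight.
Write $g=g_1+\cdots+g_k$ as in Lemma~\ref{lem.split}, and consider
$$M=\prod_{s=1}^k\ \prod_{(x,y)\in L}(u_{x,s}v_{y,s})^{g_s(x,y)}.$$

All terms in the expansion of a product $z^f$ have positive coefficients. Hence $M$ occurs in $z^f$ if and only if $f=h_1+\cdots+h_k$ for some fillings $h_s$, where $h_s$ has the margins of $g_s$.
In particular, $M$ occurs in $z^g$.

Now suppose that $M$ occurs in $z^f$ for some $f\neq g$. Then $h_s\neq g_s$ for at least one $s$, and Lemma~\ref{lem.sort} gives
$$\wt(f)=\sum_s\wt(h_s)<\sum_s\wt(g_s)=\wt(g).$$
So $c_f=0$ by the choice of $g$.
The coefficient of $M$ in the relation is thus a positive multiple of $c_g$, which is a contradiction.
\end{proof}

\section{The length-framed basis}\label{sec.length}

\subsection{The staircase}

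Identify an edge $ij$ of the complete graph on $[n]$, where $i<j$, with the point $(i,j)$ of
$$S_n=\{(i,j)\mid 1\leq i<j\leq n\}.$$
This shape is a translate of $\calL_\nu$ for $\nu=(NE)^{n-2}$. Translating a shape only renames the variables of its secant algebra.

Take points $(i_1,j_1),\ldots,(i_r,j_r)$ of $S_n$ that increase in both coordinates. Their bounding rectangle lies in $S_n$ exactly when its southeast corner does, that is, when $i_r<j_1$.
So the increasing $r$-chains of $S_n$ are precisely the $r$-crossings.
The decreasing $r$-chains are the {\em $r$-nestings}, defined by $i_1<\cdots<i_r<j_r<\cdots<j_1$.

\begin{example}
The five diagonals of a pentagon contain no $3$-crossing. Their crossing graph is a $5$-cycle, so they cannot be divided into two noncrossing sets.
Thus Lemma~\ref{lem.split} fails for the length framing, and the proof of Proposition~\ref{prop.planar} does not apply to it.
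\end{example}

\subsection{Comparing the two framings}

We obtain independence for the length framing from the planar framing, by counting.
The count we need comes from Krattenthaler's growth diagrams. It extends work of Jonsson~\cite{Jon05}, and de Mier~\cite{dM07} gives a version with prescribed margins.

\begin{proposition}[Krattenthaler~\cite{Kra06}]\label{prop.count}
For every lattice path $\nu$ and every $m\geq0$, the sets $\calP_k(\calL_\nu)$ and $\calT_k(\calL_\nu)$ contain the same number of fillings of size $m$.
\end{proposition}

In~\cite{Kra06} the Ferrers shapes are justified to the southwest. Reflecting them only exchanges the two kinds of chains.

\basisthm*
\begin{proof}
The first sentence follows from Proposition~\ref{prop.planar} and Lemma~\ref{lem.span}.
Now let $L=\calL_\nu$, and consider the component of $A_k(L)$ of size $m$.
By Proposition~\ref{prop.planar}, its dimension is the number of fillings of size $m$ in $\calP_k(L)$.
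By Lemma~\ref{lem.span}, it is spanned by the family $(z^f)$ indexed by the fillings of size $m$ in $\calT_k(L)$.
By Proposition~\ref{prop.count}, this spanning family has exactly as many members as the dimension, so it is a basis of the component.
\end{proof}

\section{The rigidity of multitriangulations}\label{sec.rigidity}

We now relate $A_k(S_n)$ to distances in dimension $2k$.
Treat the coordinates $p_{i,1},\ldots,p_{i,2k}$ of the points $p_1,\ldots,p_n$ as indeterminates over $\bbC$. For $i<j$, and for a filling $f$ of $S_n$, put
$$q_{ij}=\sum_{s=1}^{2k}(p_{i,s}-p_{j,s})^2,
\qquad
q^f=\prod_{(i,j)\in S_n}q_{ij}^{\,f(i,j)}.$$

\begin{lemma}\label{lem.degeneration}
Let $X$ be a set of fillings of $S_n$. If the family $(z^f)_{f\in X}$ is linearly independent in $A_k(S_n)$, then the family $(q^f)_{f\in X}$ is linearly independent.
\end{lemma}

\begin{proof}
For $i\in[n]$ and $s\in[k]$, set
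$$u_{i,s}=p_{i,s}+\sqrt{-1}\,p_{i,k+s},
\qquad
v_{i,s}=-p_{i,s}+\sqrt{-1}\,p_{i,k+s}.$$
This linear change of variables is invertible, so we may take these to be the indeterminates of~\eqref{eq.z}. They satisfy
$$-(u_{i,s}-u_{j,s})(v_{i,s}-v_{j,s})=(p_{i,s}-p_{j,s})^2+(p_{i,k+s}-p_{j,k+s})^2.$$
Summing over $s$ gives
\begin{equation}\label{eq.q}
q_{ij}=z_{ij}-z_{ii}-z_{jj}+z_{ji}.
\end{equation}

Grade the polynomial ring by $\deg u_{i,s}=-i$ and $\deg v_{i,s}=i$.
The four terms on the right of~\eqref{eq.q} are homogeneous, of degrees $j-i$, $0$, $0$ and $i-j$.
Since $i<j$, the component of $q_{ij}$ of highest degree is $z_{ij}$.
Consequently, the component of $q^f$ of highest degree is $z^f$.

Suppose that $\sum_{f\in X}c_fq^f=0$ is a nontrivial relation, and let $D$ be the largest value of $\deg z^f$ with $c_f\neq0$.
The component of degree $D$ of this relation is
$$\sum_{f\in X,\ \deg z^f=D}c_fz^f=0.$$
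This is a nontrivial relation among the $z^f$, contrary to the hypothesis.
\end{proof}

\rigidthm*
\begin{proof}
Let $G$ have no $(k+1)$-crossing, and regard its edge set $E$ as a subset of $S_n$.
Every filling supported on $E$ lies in $\calT_k(S_n)$.
By Theorem~\ref{thm.basis} and Lemma~\ref{lem.degeneration}, the products $q^f$ for these fillings are linearly independent.
These are all the monomials in the polynomials $q_{ij}$ with $ij\in E$, so those polynomials are algebraically independent over $\bbC$.

By the Jacobian criterion in characteristic zero, their Jacobian matrix with respect to the variables $p_{i,s}$ has a nonzero minor of order $|E|$.
This minor is a polynomial with integer coefficients. It therefore does not vanish at any real configuration whose coordinates are algebraically independent over $\bbQ$.
Hence $G$ is generically stress-free in $\bbR^{2k}$.

If $G$ is a $k$-triangulation, then $n\geq2k+1$ and $|E|=2kn-\binom{2k+1}{2}$ by~\cite{DKM02,Nak00}. So $G$ is generically minimally rigid in $\bbR^{2k}$.
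\end{proof}

The planar framing gives a companion statement. A graph has {\em queue number} at most $k$ if it has no $(k+1)$-nesting under some numbering of its vertices.

\begin{corollary}
Every graph of queue number at most $k$ is generically stress-free in $\bbR^{2k}$.
\end{corollary}

\begin{proof}
Repeat the first two paragraphs of the preceding proof with $\calP_k(S_n)$ in place of $\calT_k(S_n)$.
\end{proof}

\begin{corollary}\label{cor.cyclic}
For $n\geq2k+1$, the cyclic polytope with $n$ vertices has a realization in $\bbR^{2k}$ on whose vertices all $k$-triangulations of the $n$-gon are infinitesimally rigid.
\end{corollary}

\begin{proof}
Perturb $n$ points of the moment curve so that their coordinates become algebraically independent. The cyclic polytope is simplicial, so a small perturbation preserves its combinatorial type. Now apply Theorem~\ref{thm.rigid}.
\end{proof}

\begin{remark}
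The proof of Lemma~\ref{lem.degeneration} applies equally to $z_{ij}-z_{ji}$ and to $z_{ij}+z_{ji}$. These are the entries of generic skew-symmetric and symmetric matrices of rank $2k$. The first case recovers the hyperconnectivity theorem of~\cite{CS24}.

Crespo Ruiz and Santos~\cite{CS25} conjecture more strongly that generic points on the moment curve itself suffice in Corollary~\ref{cor.cyclic}. Our argument does not prove this. It also does not decide whether the complex of $k$-triangulations is polytopal.
\end{remark}

\section{Skew shapes and layered patterns}\label{sec.skew}

\subsection{The inequality for skew shapes}

On a general skew shape, the comparison of the two framings yields an inequality.

\skewthm*
\begin{proof}
Let $L$ be the shape, put $k=r-1$, and consider the component of $A_k(L)$ with the prescribed margins.
By Proposition~\ref{prop.planar}, the fillings with no decreasing $r$-chain index a basis of it.
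By Lemma~\ref{lem.span}, the fillings with no increasing $r$-chain index a spanning family.
\end{proof}

\begin{example}
Let $L$ be $\{0,1,2\}^2$ with the corners $(0,2)$ and $(2,0)$ removed. Three fillings have all margins equal to $1$.
The diagonal filling has an increasing $2$-chain and no decreasing one. Each of the other two has a decreasing $2$-chain and no increasing one. So the inequality can be strict.
\end{example}

\subsection{A connection with permutation patterns}

We identify a permutation $\pi$ of $[n]$ with the set of points $(x,\pi(x))$.
An {\em occurrence} of a pattern $\sigma$ is a subset of these points in the same relative order as $\sigma$, and $\Av_n(\sigma)$ is the set of permutations of $[n]$ with no such occurrence.
The direct sum $\alpha\oplus\beta$ consists of a copy of $\alpha$ and a copy of $\beta$ strictly northeast of it.
Let $\iota_r=12\cdots r$ and $\delta_r=r\cdots21$.
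A permutation $\delta_{r_1}\oplus\cdots\oplus\delta_{r_\ell}$ is called {\em layered}, and its summands are its {\em layers}.

We pass from fillings to permutations by the coloring argument of Babson and West~\cite{BW00}, in the two-sided form associated with skew shapes in~\cite{Jel08,JK21}.
Fix patterns $\alpha$ and $\beta$, either of which may be empty.
For a subset $B$ of a permutation of $[n]$, let $W(B)$ be the set of points of $[n]^2$ that have an occurrence of $\alpha$ in $B$ strictly to their southwest and an occurrence of $\beta$ in $B$ strictly to their northeast.

\begin{lemma}\label{lem.board}
Let $\pi$ be a permutation of $[n]$, and put $W=W(\pi)$ and $B=\pi\setminus W$.
Every permutation $\pi'$ of $[n]$ with $\pi'\setminus W=B$ satisfies $W(\pi')=W$.
\end{lemma}

\begin{proof}
Let $w\in W$. If $\alpha$ is nonempty, choose an occurrence of it in $\pi$, strictly southwest of $w$, whose last column is as far left as possible.
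None of its points is in $W$, since such a point would have another occurrence of $\alpha$ strictly to its southwest. So this occurrence lies in $B$.
The symmetric argument applies to $\beta$. Hence $W=W(B)\subseteq W(\pi')$.

Conversely, let $w\in W(\pi')$, and take an occurrence of $\alpha$ in $\pi'$ strictly southwest of $w$.
Either it lies in $B$, or it contains a point of $W=W(B)$.
In both cases $B$ has an occurrence of $\alpha$ strictly southwest of $w$.
The symmetric argument applies to $\beta$, so $w\in W(B)=W$.
\end{proof}

\begin{proposition}\label{prop.pattern}
For all $r\geq2$ and all $n$,
$$|\Av_n(\alpha\oplus\iota_r\oplus\beta)|\leq|\Av_n(\alpha\oplus\delta_r\oplus\beta)|.$$
The inequality is strict if $\alpha$ and $\beta$ are nonempty and $n\geq2|\alpha|+2|\beta|+r+1$.
\end{proposition}

\begin{proof}
Divide the permutations of $[n]$ into classes according to the pair $(W,B)$ of Lemma~\ref{lem.board}.
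Call a row or column of $[n]^2$ {\em free} if it misses $B$.
By that lemma, the members of a class correspond to the fillings of $W$ with sum $1$ on each free line and sum $0$ on each other line.
A member contains $\alpha\oplus\tau\oplus\beta$ exactly when it has an occurrence of $\tau$ whose bounding rectangle lies in $W$.

If $W$ contains the southwest and northeast corners of a rectangle, then it contains the whole rectangle.
The reflection $x\mapsto-x$ therefore turns $W$ into a skew shape. It turns the occurrences just described into decreasing $r$-chains when $\tau=\iota_r$, and into increasing $r$-chains when $\tau=\delta_r$.
Theorem~\ref{thm.skew} gives the inequality within each class, and we sum over the classes.

For strictness it suffices to find one class where the two counts differ.
Build a permutation $\pi$ from the points $(x_s,y_{r-s})$, where $x_0<\cdots<x_r$ and $y_0<\cdots<y_r$, by adding the following:
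\begin{itemize}
\item a copy of $\alpha$ left of column $x_0$, between rows $y_0$ and $y_1$;
\item a copy of $\alpha$ below row $y_0$, between columns $x_0$ and $x_1$;
\item a copy of $\beta$ right of column $x_r$, between rows $y_{r-1}$ and $y_r$;
\item a copy of $\beta$ above row $y_r$, between columns $x_{r-1}$ and $x_r$.
\end{itemize}
Then add a decreasing sequence northwest of all these points, to reach length $n$.

Each added point has fewer than $|\alpha|$ points of $\pi$ to its southwest, or fewer than $|\beta|$ to its northeast. So no added point is in $W(\pi)$.
The point $(x_0,y_0)$ has nothing to its southwest, and $(x_r,y_r)$ has nothing to its northeast. Every other point $(x_s,y_t)$ is in $W(\pi)$.
Thus the free lines of this class are $x_0,\ldots,x_r$ and $y_0,\ldots,y_r$, and they cut out of $W(\pi)$ a square with two corners removed.

An occurrence of length $r$ with bounding rectangle in $W(\pi)$ omits one free column and one free row. To miss both removed corners, it must omit either $x_0$ and $y_r$, or $x_r$ and $y_0$.
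Each choice determines the filling once the pattern is given.
For $\iota_r$, the two choices give two distinct fillings, which use the points $(x_0,y_r)$ and $(x_0,y_1)$ respectively.
For $\delta_r$, both choices give $\pi$.
So two members of the class contain $\alpha\oplus\iota_r\oplus\beta$, while only one contains $\alpha\oplus\delta_r\oplus\beta$.
\end{proof}

\layeredthm*
\begin{proof}
Write $\sigma=\delta_{r_1}\oplus\cdots\oplus\delta_{r_\ell}$.
Starting from $\iota_m=\iota_{r_1}\oplus\cdots\oplus\iota_{r_\ell}$, reverse the summands one at a time.
By Proposition~\ref{prop.pattern}, the number of avoiders never decreases.
When an interior summand of length $r\geq2$ is reversed, it increases strictly for $n\geq2(m-r)+r+1$, and this bound is at most $2m-1$.
\end{proof}

If all interior layers of $\sigma$ are single entries, then equality holds for every $n$, by Backelin, West and Xin~\cite{BWX07}.
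Theorem~\ref{thm.layered} thus determines exactly which layered patterns are Wilf-equivalent to the monotone pattern.
For $\sigma=1324$ the bound $n\geq7$ is sharp: the two sequences first differ at $|\Av_7(1234)|=2761$ and $|\Av_7(1324)|=2762$.

\end{document}
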